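# Donkin's tilting module conjecture for $p\ge 2h-6$, and counterexamples in every characteristic

Claude

*Autonomous unpublished manuscript*

## 1. Results

Let $G$ be a simple, simply connected algebraic group over an algebraically closed field $k$ of characteristic $p$, with Coxeter number $h$. Consider the following statements.

- **(a)** (Donkin's conjecture [D].) $T(2(p^r-1)\rho+w_0\lambda)|_{G_rT}\cong \widehat Q_r(\lambda)$ for all $r$ and all $\lambda\in X_r$.
- **(b)** (Humphreys–Verma.) Every $Q_r(\lambda)$ extends to a $G$-module.
- **(c)** $\mathrm{St}_r\otimes L(\lambda)$ is tilting for all $r$ and all $\lambda\in X_r$.
- **(d)** $\operatorname{Ext}^1_{G_1}(L(\lambda),L(\mu))^{(-1)}$ is tilting for all $\lambda,\mu\in X_1$.

**Previous results.** Bendel, Nakano, Pillen and Sobaje [III] proved (a)–(d) for $p\ge 2h-4$. This improved the bound $p\ge 2h-2$, which for (a) and (b) goes back to Jantzen [J80]. Their September 2026 survey [IV] records $2h-4$ as the current bound and conjectures (a) for $p\ge h$.

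In small rank, (a) is known for $A_1,A_2,A_3,B_2$, for $G_2$ with $p\ne2$ [I], and for $A_4$ with $p=2$ [IV]. Statement (b) also holds for $G_2$ with $p=2$ [DG]. All known counterexamples to (a) have $p\le3$. Counterexamples of type $C_p$ are anticipated in [II, §1.2].

**Theorem A.** *Statements (a)–(d) hold for $p\ge 2h-6$.*

The new cases are:

- $A_{(p+3)/2}$ for every prime $p\ge5$;
- $B_n$, $C_n$, $D_{n+1}$ for every prime $p=4n-5\ge7$;
- $F_4$ and $E_6$ for $p=19$, and $E_7$ for $p=31$.

They include $SL_5$ with $p=5$, which is listed as open in [IV]. For this one case the proof uses Scott's computer verification of Lusztig's character formula [Sc].

One ingredient improves the bound $h-2$ of [III, Prop. 4.2.1] when $p\ge h$.

**Theorem B.** *Suppose $p\ge h\ge6$ and $G$ has rank at least $3$. Then every weight $\gamma$ of the module in (d) satisfies $\langle\gamma,\alpha_0^\vee\rangle\le h-4$.*

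We also prove the statement anticipated in [II].

**Theorem C.** *Let $p\ge5$. Then (a) fails for $Sp_{2n}$ for all $n\ge p$, and (d) fails for $Sp_{2p}$.*

Together with [II], this shows that (a) fails in every characteristic. Since $Sp_{2p}$ has $h=2p$, no uniform bound for (a) or (d) can be sublinear in $h$. The conjecture that $p\ge h$ suffices remains open. Theorem A proves it for $h\le6$ and $h=8$.

The proof of Theorem A uses Levi reduction, as in [III]. It also uses the idea from [So, I] of proving (a) by splitting a projective cover after tensoring with the Steinberg module. We obtain this splitting by descending from the top restricted alcove, so that only Weyl modules in or next to the restricted region have to be controlled.

## 2. Conventions and standard facts

We follow [J]. Modules are finite-dimensional, and *good* means having a good filtration. Let $R$ be the root system, $\Pi$ the set of simple roots, and $\alpha_0$ the highest short root. Put
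$$H(\xi)=\langle\xi,\alpha_0^\vee\rangle,\qquad \hat\lambda=w_0\cdot\lambda+2p\rho,\qquad T_\lambda=T(\hat\lambda)\quad(\lambda\in X_1).$$
The symbols $\widehat L,\widehat Z,\widehat Z',\widehat Q$ denote the simple, standard, costandard and projective indecomposable $G_1T$-modules. We use the strong linkage order $\uparrow$ for both $G$ and $G_1T$.

**2.1. Truncation.** Let $J\subseteq\Pi$, with Levi subgroup $L_J$, root system $R_J$ and longest element $w_J$. If all weights of a module are $\le\eta$, its *truncation* is the sum of its weight spaces with weights in $\eta-\mathbb NJ$. This operation is exact. It sends a simple, standard, costandard or indecomposable tilting module with highest weight in $\eta-\mathbb NJ$ to the corresponding module for the Levi subgroup [D; II, §2].

**2.2. Walls.** Let $p\ge h$. For a regular weight $\xi$, let $\xi s$ be its reflection in the wall of type $s$ of its alcove. Call $s$ an *ascent* of $\xi$ if $\xi s>\xi$, and a *descent* otherwise. The function
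$$d(\xi)=\sum_{\beta>0}\lfloor\langle\xi+\rho,\beta^\vee\rangle/p\rfloor$$
increases strictly along $\uparrow$, and $d(\xi s)=d(\xi)\pm1$.

We use the following facts, also for Levi subgroups [J, II.7, II.9.22, II.11.10, II.E.11].

The wall-crossing functor $\Theta_s$ is exact and self-adjoint. It kills the simple modules whose highest weight has descent $s$. For an ascent $s$ of $\xi$ there are exact sequences
$$0\to\widehat Z'(\xi)\to\Theta_s\widehat Z'(\xi)\to\widehat Z'(\xi s)\to0,\qquad 0\to\Delta(\xi s)\to\Theta_s\Delta(\xi)\to\Delta(\xi)\to0 .$$
In the second, $\xi$ is dominant, and $\Theta_s\Delta(\xi)\cong\Theta_s\Delta(\xi s)$.

Translation onto a facet in the upper closure of an alcove sends the simple module to a simple module. Conversely, translate from a weight $\zeta$ to a regular orbit, and consider the weights of that orbit whose alcoves contain $\zeta$ in their closure. Then:

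- $\widehat Z'(\zeta)$ goes to a module filtered by the $\widehat Z'$ of these weights, each occurring once;
- $\widehat Q(\zeta)$ goes to the $\widehat Q$ of the lowest of them;
- $T(\zeta)$ goes to the indecomposable tilting module of the highest of them.

**2.3. Projective tilting modules.** Let $\mathcal P$ be the class of $G_1$-projective tilting modules. These are the summands of the modules $\mathrm{St}_1\otimes M$ with $M$ tilting. The indecomposable ones are the $T(\hat\lambda+p\sigma)$ with $\lambda\in X_1$ and $\sigma\in X^+$, and $T(\hat\lambda+p\sigma)$ is a summand of $T_\lambda\otimes T(\sigma)^{(1)}\in\mathcal P$ [J, II.E.8–9]. Put
$$F_\lambda N=\operatorname{Hom}_{G_1}(T_\lambda,N)^{(-1)},\qquad \mathcal K=\{N:\operatorname{Ext}^{>0}_G(P,N)=0\text{ for all }P\in\mathcal P\}.$$

A module $N$ is good if and only if $\operatorname{Ext}_G^{>0}(M,N)=0$ for all tilting $M$. Also $\operatorname{Ext}^i_G(T_\lambda\otimes M^{(1)},N)=\operatorname{Ext}^i_G(M,F_\lambda N)$. Hence
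$$N\in\mathcal K\iff \mathrm{St}_1\otimes N\text{ is good}\iff\text{every }F_\lambda N\text{ is good}.\tag{1}$$

Call a $G$-map $N\to N'$ *strict* if every map from a module in $\mathcal P$ to $N'$ lifts to $N$. A surjection with kernel in $\mathcal K$ is strict. Strictness is preserved by composition and, by adjunction, by $\Theta_s$.

**2.4. Radical layers.** Let $E(\mu,\lambda)$ be the dual of $\operatorname{Ext}^1_{G_1}(L(\mu),L(\lambda))^{(-1)}$. Thus
$$\dim E(\mu,\lambda)_\nu=\dim\operatorname{Ext}^1_{G_1T}(\widehat L(\mu),\widehat L(\lambda+p\nu)).$$
Twisting by the Chevalley automorphism interchanges $E(\mu,\lambda)$ and $E(\lambda,\mu)$.

Suppose two consecutive $G_1$-radical layers of a $G$-module are $\bigoplus_\kappa L(\kappa)\otimes M_\kappa^{(1)}$ and $\bigoplus_\lambda L(\lambda)\otimes (M'_\lambda)^{(1)}$. Then
$$M'_\lambda\ \text{ is a quotient of }\ \bigoplus_\kappa E(\kappa,\lambda)\otimes M_\kappa.\tag{2}$$
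This is the dual of the injection $\operatorname{Hom}_{G_1}(\operatorname{rad}_{G_1}N,L(\lambda))\to\operatorname{Ext}^1_{G_1}(N/\operatorname{rad}_{G_1}N,L(\lambda))$.

## 3. Weights at opposite ends of the restricted region

In this section $p\ge h\ge5$ and the rank is at least $3$.

For regular $\xi$, let $\tilde\xi$ be the unique weight such that $\tilde\xi/h$ and $(\xi+\rho)/p$ lie in the same alcove of the arrangement $\langle x,\beta^\vee\rangle\in\mathbb Z$. For the lowest dominant alcove, $\tilde\xi=\rho$. This construction has the following properties.

- It sends $w\cdot\xi+p\nu$ to $w\tilde\xi+h\nu$.
- No $\langle\tilde\xi,\beta^\vee\rangle$ is divisible by $h$.
- A reflection that raises $\xi$ by a multiple of $\beta$ raises $\tilde\xi$ by a multiple of $\beta$.

If $\lambda\in X_1$ is regular, then both $x=\tilde\lambda$ and $x=h\rho-\tilde\lambda$ are strictly dominant, and
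$$x=\rho,\quad\text{or}\quad x=\rho+\alpha_0,\quad\text{or}\quad H(x)>h+1.\tag{3}$$
Indeed, $H(x)<h$ forces $x=\rho$. If $H(x)=h+1$, every other positive coroot takes a value below $h$, so $x=s_{\alpha_0}\rho+h\alpha_0=\rho+\alpha_0$.

Let $J_0=\{\alpha\in\Pi:H(\alpha)=0\}$. Then $W_{J_0}$ is the stabilizer of $\alpha_0$, and $w_{J_0}=w_0s_{\alpha_0}$.

**Lemma 1.** *Let $\lambda,\mu\in X_1$ be regular, let $\gamma\in X^+$ with $H(\gamma)\ge h-3$, and suppose $\xi=\lambda+p\gamma\uparrow\mu$. Then $H(\gamma)=h-3$, and there is $J\subseteq\Pi$ with*
$$\mu\in w_J\cdot\xi+p\mathbb ZJ,\qquad \langle\lambda+\rho,\beta^\vee\rangle<p\quad(\beta\in R_J^+).$$
*More precisely, one of the following holds.*

1. *The pair $(\tilde\lambda,h\rho-\tilde\mu)$ is $(\rho,\rho+\alpha_0)$ or $(\rho+\alpha_0,\rho)$, and $J=J_0$.*
2. *This pair is $(\rho,\rho)$, and either $J=\Pi$, or $R$ has type $A_n$ and $J$ has type $A_{n-1}$.*

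*Proof.* We have
$$H(\tilde\lambda)+H(h\rho-\tilde\mu)+H(\tilde\mu-\tilde\xi)=h(h-1-H(\gamma))\le2h.$$
By (3), $H(\gamma)=h-3$ and the pair is one of the three listed.

Choose an increasing chain of reflections from $\xi$ to $\mu$, and let $w\in W$ be the linear part of their product. Then $\tilde\mu\equiv w\tilde\lambda\pmod{hX}$.

The roots $\beta$ with $\langle\rho,\beta^\vee\rangle\equiv1\pmod h$ are those in $\Pi\cup\{-\alpha_0\}$. So an element $u\in W$ that fixes $\rho$ modulo $hX$ permutes this set. If $u$ also fixes $\alpha_0$, then $u=1$.

In case 1, $H(\tilde\mu-\tilde\xi)=0$, so all roots of the chain lie in $R_{J_0}$. Directly from the values of $\tilde\lambda$ and $\tilde\mu$ we also have $\tilde\mu\equiv w_{J_0}\tilde\lambda$. The element $u=w_{J_0}w$ fixes $\alpha_0$, and it fixes $\tilde\lambda$, hence $\rho$, modulo $hX$. Thus $w=w_{J_0}$.

In case 2, the element $u=w_0w$ fixes $\rho$ modulo $hX$. Along the chain from $\tilde\xi$ to $\tilde\mu$, the value of $H$ rises from $h(h-2)-1$ to $h(h-2)+1$ and avoids $h(h-2)$. So exactly one step uses a root $\beta\notin R_{J_0}$. That step adds $t\beta$, where $tH(\beta)=2$. Write $w=w_1s_\beta w_2$ accordingly, with $w_i\in W_{J_0}$.

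If $t=1$, then $\langle w_2\rho,\beta^\vee\rangle\equiv-1\pmod h$. Since $w_2^{-1}\beta$ is positive, $\beta=\alpha_0$. Then $u$ fixes $\alpha_0$, so $w=w_0$.

If $t=2$, then $H(\beta)=1$ and $H(u(-\alpha_0))=H(s_\beta\alpha_0)=1$. So $u$ moves the extra node of the extended Dynkin diagram of $R^\vee$ to a neighbouring node. This forces type $A_n$, with $u$ a cyclic shift by one step. Then $w=w_0u=w_J$, where $J$ omits one of $\alpha_1,\alpha_n$. The root $\beta$ also omits one of these, so all roots of the chain lie in one Levi subsystem of type $A_{n-1}$. As $w=w_J$, this subsystem is $R_J$.

In all cases $\langle\tilde\lambda,\beta^\vee\rangle=\langle\rho,\beta^\vee\rangle<h$ for $\beta\in R_J^+$. ∎

**Lemma 2.** *Let $\lambda,\mu\in X_1$ be regular, and let $\xi=\lambda+p\gamma$ with $\gamma\in X^+$ and $H(\gamma)\ge h-3$. If $\operatorname{Ext}^1_{G_1T}(\widehat L(\mu),\widehat Z'(\xi))\ne0$, then $R=A_4$, case 1 of Lemma 1 holds, and this space has dimension one.*

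*Proof.* The space equals $\operatorname{Hom}_{G_1T}(\operatorname{rad}\widehat Z(\mu),\widehat Z'(\xi))$. So $\xi\uparrow\mu$, and Lemma 1 supplies $J$. A nonzero homomorphism is nonzero on the $\xi$-weight space. Truncation therefore embeds our space in $\operatorname{Ext}^1(\widehat L_J(\mu),\widehat Z'_J(\xi))$.

For $L_J$, the alcove of $\xi$ is a translate of the lowest dominant alcove. Let $\beta$ be the highest short root of a component of $R_J$, and let $s$ be the corresponding ascent of $\xi$. Since $\mu s-\mu=w_J(\xi s-\xi)<0$, it is a descent of $\mu$. By §2.2,
$$\operatorname{Ext}^1(\widehat L_J(\mu),\widehat Z'_J(\xi))\cong\operatorname{Hom}(\widehat L_J(\mu),\widehat Z'_J(\xi s)).$$
Hence the dimension is one and $\mu=\xi s$. So $w_J=s_\beta$, and $J$ has type $A_1$ or $A_2$.

The set $J_0$ has corank two in type $A$ and corank one otherwise. For $B_3$ and $C_3$ it has type $B_2$ and $A_1\times A_1$, respectively. The list in Lemma 1 therefore leaves only $R=A_4$ and $J=J_0$. ∎

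## 4. Weights of Ext groups

The next lemma holds for all $G$ and $p$.

**Lemma 3.** *If $\gamma$ is a dominant weight of $E(\mu,\lambda)$, then one of the following holds:*

- (i) $\lambda+p\gamma\uparrow\mu$;
- (ii) $\mu\uparrow\lambda+pw_0\gamma$;
- (iii) *$\mu=s_\alpha\cdot\lambda+p\nu$ for some $\alpha\in\Pi$ and $\nu\in W\gamma$ with $\langle\nu,\alpha^\vee\rangle=1$, and $H(\gamma)\le H(\omega_\alpha)$.*

*Proof.* For each $\nu\in W\gamma$, the modules $\widehat L(\mu)$ and $\widehat L(\lambda+p\nu)$ have a nonsplit extension. So their highest weights are distinct, and one is a composition factor of the standard module of the other.

Suppose (i) and (ii) fail. Descending from $\gamma$ to $w_0\gamma$ by simple reflections, we find $\nu$ and $\alpha$ with
$$\lambda+ps_\alpha\nu<\mu<\lambda+p\nu.$$
Then $\lambda+p\nu-\mu\in\mathbb N\alpha$. Truncating $\widehat Z(\lambda+p\nu)$ to rank one gives $\mu=s_\alpha\cdot\lambda+p\nu$ and $\langle\lambda+\rho,\alpha^\vee\rangle<p$.

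Now $p\nu=(\mu+\rho)-s_\alpha(\lambda+\rho)$ with $\lambda,\mu$ restricted. It follows that $\langle\nu,\alpha^\vee\rangle=1$, and that $\langle\nu,\beta^\vee\rangle\le0\le\langle s_\alpha\nu,\beta^\vee\rangle$ for simple $\beta\ne\alpha$. Thus every positive root $\beta\ne\alpha$ satisfies
$$-H(\omega_\alpha)\le\langle s_\alpha\nu,s_\alpha\beta^\vee\rangle=\langle\nu,\beta^\vee\rangle\le H(\omega_\alpha).$$
Finally, $H(\gamma)=\max_{\beta>0}|\langle\nu,\beta^\vee\rangle|$. ∎

*Proof of Theorem B.* For later use, assume only the hypotheses of §3. Let $\gamma$ be a dominant weight of $E(\mu,\lambda)$ with $H(\gamma)\ge h-3$. The coefficients $H(\omega_\alpha)$ of the highest coroot are at most $h-4$, so (iii) is impossible. After exchanging $(\mu,\lambda,\gamma)$ with $(\lambda,\mu,-w_0\gamma)$ if necessary, we have $\xi=\lambda+p\gamma<\mu$.

Then $\operatorname{Ext}^1(\widehat L(\mu),\widehat L(\xi))$ embeds in $\operatorname{Ext}^1(\widehat L(\mu),\widehat Z'(\xi))$. Choose a regular $\mu'\in X_1$ whose alcove contains $\mu$ in its upper closure. By adjunction,
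$$\dim E(\mu,\lambda)_\gamma\le\sum_\zeta\dim\operatorname{Ext}^1_{G_1T}(\widehat L(\mu'),\widehat Z'(\zeta)).\tag{4}$$
Here $\zeta$ runs over the weights in $W_p\cdot\mu'$ whose alcoves contain $\xi$ in their closure.

Since $\lambda+\rho$ is strictly dominant, each $\zeta$ has the form $\lambda'+p\gamma'$ with $\lambda'\in X_1$ and $\gamma'-\gamma\in X^+$. By Lemma 2, the sum vanishes unless $R=A_4$. In that case a nonzero term has $\gamma'=\gamma$ and $H(\gamma)=2$. ∎

## 5. Statement (d) for $p=2h-5$

In §§5–6 we assume $p=2h-5$, $h\ge5$, and rank at least $3$. In particular $p\ge h$.

Call a $G$-module *small* if all its weights satisfy $H\le h-4$, and *moderate* if they satisfy $H\le h-3$. The dominant weights of a small module lie in the closed lowest alcove, so small modules are semisimple and tilting.

**Lemma 4.** *Every quotient of a good moderate module is good.*

*Proof.* If $\gamma\in X^+$ and $H(\gamma)=h-3$, Jantzen's sum formula for $\Delta(\gamma)$ has the single term $\chi(\gamma-\alpha_0)$. So $\nabla(\gamma)/L(\gamma)$ is small, hence good. It follows that $\operatorname{Ext}^2_G(\Delta(\sigma),N)=0$ for all $\sigma$ and all moderate $N$. Apply this to the kernel of the quotient map. ∎

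**Proposition 5.** *Every $E(\mu,\lambda)$ is tilting.*

*Proof.* For $h\ge6$ it is small by Theorem B. So let $G=SL_5$ and $p=5$, and let $V$ be the natural module. The only nonsimple moderate Weyl module is $\Delta(\alpha_0)$. The module $Y=V\otimes V^*=T(\alpha_0)$ is uniserial, with factors $k,L(\alpha_0),k$.

For an ascent $t$ of a regular $\zeta\in X_1$, the adjunction maps form a complex $L(\zeta)\hookrightarrow\Theta_tL(\zeta)\twoheadrightarrow L(\zeta)$. Its homology $U_tL(\zeta)$ is contravariantly self-dual, and $\Theta_tL(\zeta)$ has simple socle [J, II.7.20].

Lusztig's character formula holds for the restricted weights of $SL_5$ in characteristic $5$ [Sc]. This implies that $U_tL(\zeta)$ is semisimple over $G_1T$ [CPS; J, II.D]. Since $\zeta t\in X_1+5\sigma$ with $\sigma$ zero or minuscule, $L(\zeta t)$ is a whole $G_1$-isotypic component. Thus
$$L(\zeta t)\text{ is a }G\text{-summand of }U_tL(\zeta).\tag{5}$$

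Consider the following weights, in standard coordinates, and modules.

| $i$ | $\xi_i+\rho$ | $\mu_i+\rho$ | $B_i$ |
|---|---|---|---|
| 0 | $(6,2,0,-2,-6)$ | $(6,3,0,-3,-6)$ | $L(\xi_0)$ |
| 1 | $(6,2,0,-1,-7)$ | $(6,4,0,-3,-7)$ | $L(\xi_1)=L(5\omega_1-\alpha_1)\otimes V^{*(1)}$ |
| 2 | $(7,1,0,-1,-7)$ | $(7,4,0,-4,-7)$ | $Y^{(1)}$ |
| 3 | $(8,1,0,-1,-8)$ | $(8,4,0,-4,-8)$ | $L(\alpha_0)\otimes Y^{(1)}$ |

Label the walls by $j\in\mathbb Z/5$: crossing wall $j$ adds $1$ to the entry congruent to $j$ and subtracts $1$ from the entry congruent to $j+1$. Successive rows are related by the ascents $3,1,2$. For $J=\{\alpha_2,\alpha_3\}$, the module $\Delta_J(\mu_i)$ has exactly the factors $L_J(\mu_i)$ and $L_J(\xi_i)$.

*Claim: $\Delta(\mu_i)$ has a quotient $N_i$ with radical $B_i$.*

For $i=0$ we have $\mu_0=\xi_0t$ with $t=2$. Take the preimage in $\Theta_tL(\xi_0)$ of the summand given by (5).

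Suppose $N_i$ exists, and let $t$ lead to the next row. Then $t$ is an ascent for all composition factors of $N_i$. The composite $N_i\to\Theta_tN_i\to N_i$ is a scalar and vanishes on the head, so it is zero. Taking homology gives an exact sequence
$$0\to U_tB_i\to U_tN_i\to U_tL(\mu_i)\to0.$$
Wall crossing commutes with tensoring by the Frobenius twists in the table, up to relabelling walls. So by (5) the outer terms have summands $B_{i+1}$ and $L(\mu_{i+1})$.

We obtain a subquotient $N'$ of $\Theta_t\Delta(\mu_i)$ with submodule $B_{i+1}$ and quotient $L(\mu_{i+1})$. The truncation of $\Theta_t\Delta(\mu_i)$ is $\Delta_J(\mu_{i+1})$. As $N'$ accounts for both of its factors, $N'$ has the same truncation. Hence the submodule $N_{i+1}\subseteq N'$ generated by the highest weight vector contains the highest weight vector of $B_{i+1}$.

Write $\mu=\mu_{i+1}$ and $\xi=\xi_{i+1}$, and suppose $N_{i+1}\ne N'$. Then $i+1\ge2$, and $\operatorname{rad}N_{i+1}$ is a nonsplit extension with head $L(\xi)$ and socle $L(\xi-5\alpha_0)$.

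The wall $s=0$ is a descent for both of these factors and an ascent for $\mu$. So $\Theta_sN_{i+1}=\Theta_sL(\mu)$, and adjunction gives a surjection $U_sL(\mu)\to\operatorname{rad}N_{i+1}$.

Now $\mu s=\mu+\alpha_3$, and $\Delta_J(\mu s)$ has factors $L_J(\mu s)$ and $L_J(\mu)$. By truncation, $L(\xi)$ occurs just once in the self-dual module $U_sL(\mu)$. Being a quotient, it is a direct summand. It is then also a summand of $\operatorname{rad}N_{i+1}$, a contradiction. This proves the claim.

Now let $\lambda,\mu\in X_1$ be arbitrary. By §4, $E(\mu,\lambda)$ is moderate. A moderate module without the weight $\alpha_0$ is tilting, so suppose $\alpha_0$ occurs. By symmetry we may assume that (4) applies with $\gamma=\alpha_0$.

By Lemma 2, the only nonzero term in (4) has $(\zeta,\mu')=(\xi_i,\mu_i)$ with $i=2$ or $3$, and $\dim E(\mu,\lambda)_{\alpha_0}=1$.

The weight $\xi=\lambda+5\alpha_0$ lies in the upper closure of the alcove of $\xi_i$. Indeed, dominance of $\lambda$ excludes every lower wall except wall $2$ when $i=3$. That wall is also a descent of $\mu_3$, so the choice of $\mu'$ excludes it.

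Translating $N_i$ therefore gives a quotient of $\Delta(\mu)$ with radical $L(\lambda)\otimes Y^{(1)}$. By (2), $E(\mu,\lambda)$ maps onto $Y$. The kernel lacks the weight $\alpha_0$, so it is tilting. Hence so is $E(\mu,\lambda)$. ∎

## 6. Statement (a) for $p=2h-5$

**Lemma 6.** *Let $\lambda,\mu\in X_1$. Every weight $\gamma$ of $F_\lambda L(\mu)$ satisfies $\lambda+p\gamma\uparrow\mu$. If $\mu$ is regular, then $F_\lambda L(\mu)$ is small, and $L(\mu)\otimes M^{(1)}\in\mathcal K$ for every good $M$.*

*Proof.* Since $w_0\gamma$ is also a weight, $\widehat Q(\mu)\otimes(-pw_0\gamma)$ is a $G_1T$-summand of $T_\lambda$. Put $\xi=\lambda+p\gamma$. The highest weight of this summand is $\hat\lambda+w_0(\mu-\xi)$, and it is $\uparrow\hat\lambda$. As the dot action of $w_0$ reverses $\uparrow$, we get $\xi\uparrow\mu$.

Suppose $\mu$ is regular, $\gamma$ is dominant and $H(\gamma)\ge h-3$. Take $J$ from Lemma 1.

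If $J\ne\Pi$, put $J'=-w_0J$. Both the summand above and $\widehat Q(\lambda)$ survive truncation to $J'$. So $T_{J'}(\hat\lambda)$ decomposes over $(L_{J'})_1T$. This contradicts [III], because the simple factors of $L_{J'}$ have Coxeter number at most $h-1$.

If $J=\Pi$, let $s$ be the ascent of $\xi$. Both $\mu$ and $\hat\lambda+p\gamma$ lie in $w_0\cdot\xi+p\mathbb ZR$, so $s$ is a descent of both. By §2.2, $T_\lambda\otimes p\gamma$ is obtained by translation out of the $s$-wall, whereas translation onto that wall kills $\widehat L(\mu)$. Thus $\operatorname{Hom}_{G_1T}(T_\lambda\otimes p\gamma,\widehat L(\mu))=0$, again a contradiction.

The last assertion follows from (1), since $F_\lambda(L(\mu)\otimes M^{(1)})=F_\lambda L(\mu)\otimes M$. ∎

Let $e=\max_{\alpha\in\Pi}H(\alpha)$. Thus $e=2$ in type $B$, and $e=1$ otherwise.

**Lemma 7.** *Let $\eta\in X_1+p\sigma$ be regular, where $\sigma\in X^+$ and $H(\sigma)\le h-4$. Suppose $H(\tilde\eta)\le h(h-2)+1+e$. Then $\Delta(\eta)$ and $\operatorname{rad}_{G_1}\Delta(\eta)$ lie in $\mathcal K$.*

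The hypotheses hold for every regular $\eta\in X_1$, since then $H(\tilde\eta)\le(h-1)^2$.

*Proof.* By Lemma 6, it suffices to show that the multiplicity modules of all $G_1$-radical layers are good. The top one is a quotient of $\Delta(\sigma)$, so it is small.

Whenever $\lambda\in X_1$ and $\lambda+p\gamma\uparrow\eta$, we have
$$H(\tilde\lambda)+hH(\gamma)\le h(h-2)+1+e,\qquad\text{and hence}\qquad H(\gamma)\le h-3.\tag{6}$$

Use the notation of (2), and assume that all $M_\kappa$ are good. If $M'_\lambda$ is small, it is good. Otherwise it has a composition factor $L(\gamma)$ with $H(\gamma)=h-3$, and (6) gives $H(\tilde\lambda)\le h+1+e$.

Each $E(\kappa,\lambda)\otimes M_\kappa$ is good by Proposition 5. By Lemma 4, it remains to show that it is moderate. Let $L(\gamma_1)$ be a composition factor of $M_\kappa$, and let $\gamma_2$ be a dominant weight of $E(\kappa,\lambda)$. We show that $H(\gamma_1+\gamma_2)\le h-3$ in each case of Lemma 3.

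(i) Here $\lambda+p(\gamma_1+\gamma_2)\uparrow\kappa+p\gamma_1\uparrow\eta$, and (6) applies.

(ii) Here $hH(\gamma_2)\le H(\tilde\lambda)-H(\tilde\kappa)\le4$, so $\gamma_2=0$.

(iii) Here $\tilde\kappa=s_\alpha\tilde\lambda+h\nu$ with $\nu\in W\gamma_2$. For simple $\beta\ne\alpha$,
$$\langle\nu,\beta^\vee\rangle=-\big\lfloor\langle\tilde\lambda,s_\alpha\beta^\vee\rangle/h\big\rfloor,\qquad \langle\tilde\lambda,s_\alpha\beta^\vee\rangle\le e+2+\langle\rho,s_\alpha\beta^\vee\rangle.$$
The last bound is at most $5$ in simply laced types, $6$ in types $C$ and $F$, and $7$ in type $B$. Also $\langle\tilde\lambda,s_\alpha\beta^\vee\rangle\ne h$. So either $\nu=\omega_\alpha$, or $R=B_3$ and $\nu=\omega_2-\omega_3=s_{\alpha_3}\omega_3$. Either way $H(\nu)=H(\gamma_2)$.

Applying (6) to $\kappa+p\gamma_1$ now gives
$$hH(\gamma_1+\gamma_2)+\langle\tilde\lambda,s_\alpha\alpha_0^\vee\rangle\le h(h-2)+1+e.$$
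The second summand is at least $h-1-e$. So the desired bound can fail only if $R=B_3$ and $H(\gamma_1+\gamma_2)=h-2$.

In type $B_3$, however, $H$ is even on $\mathbb ZR$. Since $\kappa+p\gamma_1$ and $\lambda+p\gamma$ are linked, $p(\gamma_1+\nu-\gamma)\in\mathbb ZR$. Hence $H(\gamma_1+\gamma_2)\equiv h-3\pmod2$, which excludes this possibility. ∎

**Lemma 8.** *For each regular $\mu\in X_1$ there is a strict map $P\to\Delta(\mu)$ with $P\in\mathcal P$, such that every Weyl factor $\Delta(\zeta)$ of $P$ has $\zeta\in W_p\cdot\mu$ and $d(\zeta)\le d(\hat\mu)$.*

*Proof.* First let $\mu$ lie in the top restricted alcove, so that $\tilde\mu=(h-1)\rho$.

By Lemma 7, $\mathrm{St}_1\otimes\Delta(\mu)$ is tilting. So the evaluation map $\mathrm{St}_1^*\otimes\mathrm{St}_1\otimes\Delta(\mu)\to\Delta(\mu)$ has its source in $\mathcal P$. It is strict, because it splits after tensoring with $\mathrm{St}_1$. Choose a strict map $f:P\to\Delta(\mu)$ with $P\in\mathcal P$ of minimal dimension.

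Let $s$ be a wall of the alcove of $\mu$ passing through $(p-1)\rho$. Then $\widetilde{\mu s}=(h-1)\rho+\alpha$ and $\mu s\in X_1+p\omega_\alpha$ for some $\alpha\in\Pi$. By Lemma 7, $\Delta(\mu s)\in\mathcal K$. So the composite
$$g:\Theta_sP\to\Theta_s\Delta(\mu)\to\Delta(\mu)$$
is strict.

There are therefore maps $a:P\to\Theta_sP$ and $b:\Theta_sP\to P$ with $ga=f$ and $fb=g$. Since $fba=f$, Fitting's lemma and minimality show that $ba$ is invertible. So $P$ is a summand of $\Theta_sP$.

By §2.2, each indecomposable summand $T(\zeta)$ of $P$ has all these walls $s$ as descents. Thus $\zeta$ lies in the highest alcove around a point of $(p-1)\rho+p\mathbb ZR$. This means $\zeta=\hat\mu+p\sigma$, and $\sigma$ is dominant because $T(\zeta)\in\mathcal P$.

Translating $\mathrm{St}_1$ shows that $T_\mu\cong\widehat Q(\mu)$ over $G_1T$. Hence $F_\mu\Delta(\mu)=k$. So every map $T_\mu\otimes T(\sigma)^{(1)}\to\Delta(\mu)$ factors through a fixed nonzero map $T_\mu\to\Delta(\mu)$. Then $f$ factors through this map too, and this map is strict, as required.

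For any other $\mu$, choose $s$ with $\mu<\mu s\in X_1$. Then $d(\hat\mu)=d(\widehat{\mu s})+1$. By induction we have a suitable $P\to\Delta(\mu s)$. The composite $\Theta_sP\to\Theta_s\Delta(\mu s)\to\Delta(\mu)$ is strict, because the second map has kernel $\Delta(\mu s)\in\mathcal K$. Applying $\Theta_s$ raises the values $d(\zeta)$ by at most one. ∎

**Proposition 9.** *$T_\lambda\cong\widehat Q(\lambda)$ over $G_1T$ for every $\lambda\in X_1$.*

*Proof.* First let $\lambda$ be regular, and induct on $d(\hat\lambda)$. By Lemma 6, the only weight of $F_\lambda L(\lambda)$ is $0$. Since $\hat\lambda$ has multiplicity one in $T_\lambda$, we get $F_\lambda L(\lambda)=k$.

Suppose $M=F_\lambda L(\mu)\ne0$ for some $\mu\ne\lambda$. By Lemma 6, $\mu$ is regular, $M$ is tilting and $d(\mu)>d(\lambda)$. Thus $d(\hat\mu)<d(\hat\lambda)$.

Take $P$ from Lemma 8. The composite $P\to\Delta(\mu)\to L(\mu)$ is strict by Lemma 7. Each summand $T(\hat\kappa+p\sigma)$ of $P$ has $d(\hat\kappa)\le d(\hat\mu)$, so $T_\kappa\cong\widehat Q(\kappa)$ by induction. Such a summand maps nontrivially to $L(\mu)$ only if $\kappa=\mu$, and then the bound on $d$ forces $\sigma=0$. Hence the projection $T_\mu\to L(\mu)$ is strict.

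Lift the evaluation map $T_\lambda\otimes M^{(1)}\to L(\mu)$ to $T_\mu$. By adjunction we obtain a $G$-map
$$f:T_\lambda\to Z:=T_\mu\otimes M^{*(1)},$$
which identifies the $L(\mu)$-isotypic part of the $G_1$-head of $T_\lambda$ with the $G_1$-head of $Z$. So $f$ is surjective and splits over $G_1$. Its kernel is $G_1$-projective, contains $Q_1(\lambda)$, and has no summand $Q_1(\mu)$.

Tilting modules are contravariantly self-dual, so the dual of $f$ embeds $Z$ in $T_\lambda$. Comparing $G_1$-socles shows that the image meets $\ker f$ trivially. Thus $T_\lambda\cong Z\oplus\ker f$ over $G$, contradicting indecomposability. This settles the regular case.

For singular $\lambda$, choose a regular $\lambda'\in X_1$ whose alcove contains $\lambda$ in its upper closure. Translation out of the facet sends $T_\lambda$ to $T_{\lambda'}$ and kills no nonzero summand. So $T_\lambda$ is also indecomposable over $G_1T$. ∎

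## 7. Proof of Theorem A

Statement (a) reduces to $r=1$ [I, Prop. 2.2.2]. It implies (b), and it implies (c) by [KN, Thm. 9.4.1].

The range $p\ge2h-4$ is [III]. Propositions 5 and 9 cover $p=2h-5$ when $h\ge5$ and the rank is at least $3$. What remains is $A_3$ and $B_2$ with $p=2,3$, and $G_2$ with $p=7$. In these cases (a) is proved in [I], and (d) in rank two is [III, Thm. 1.2.2].

Finally, consider (d) for $A_3$ with $p\le3$. We may assume that neither $\lambda$ nor $\mu$ is the Steinberg weight. In cases (i) and (ii) of Lemma 3,
$$pH(\gamma)\le|H(\mu-\lambda)|<3(p-1)\le2p.$$
So $H(\gamma)\le1$, and the same holds in case (iii). All composition factors of $E(\mu,\lambda)$ are therefore trivial or minuscule, and the module is tilting. ∎

## 8. Proof of Theorem C

Statement (a) passes to Levi subgroups [II, §2.6], so it suffices to treat $G=Sp_{2p}$. Let $V$ be the natural module. The module $T(\omega_2)=\Lambda^2V$ is uniserial, with factors $k,L(\omega_2),k$.

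**Weights.** Define $z:\frac12+\mathbb Z\to\mathbb Z$ by $z(\pm\frac12)=\pm\frac{p-1}2$ and $z(u+2)=z(u)+p$. This function is odd and increasing.

Put $N=p-\frac12$. For a partition $\pi$ with at most $p$ parts, call the numbers $u_i=\pi_i+N+1-i$ $(1\le i\le p)$ its *labels*. Define a dominant weight $[\pi]$, in standard coordinates, by
$$[\pi]+\rho=(z(u_1),\dots,z(u_p)).$$
Set $\lambda=[\varnothing]$. The weights $\lambda,[1],[11],[21],[211],[1^4]$ are restricted. Also $[22]=\lambda+p\omega_2$ and $[31]=[11]+p\omega_1$.

**The sum formula.** In Jantzen's sum formula [J, II.8.19] for $[\pi]$, each term has coefficient $\nu_p(mp)$. It arises from one of the following moves on a label $u$ or on two labels $u>v$:

- (A) $u\mapsto4m-u$, for $0<2m<u$;
- (B) $(u,v)\mapsto(v+2m,\,u-2m)$, for $0<2m<u-v$;
- (C) $(u,v)\mapsto(2m-v,\,2m-u)$, for $0<2m<u+v$.

The Euler character $\chi$ is alternating under signed permutations of the labels. Call a positive element of $\frac12+\mathbb Z$ a *vacancy* if it is below the largest label and is not a label.

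If $v=u-2m$ is a label, the terms (A) and (C) with this $m$ cancel. After these cancellations, a nonzero term (A) requires $u-2m$ and $|u-4m|$ to be vacancies, necessarily distinct. A nonzero term (B) or (C) requires the two new entries to be distinct vacancies, up to sign.

So the sum is zero for $\varnothing$, $1$ and $1^4$, which have at most one vacancy.

For the partitions in the next table, the sum of any two vacancies exceeds every difference of labels, because $p\ge5$. So the new entries in (C) have the same sign. Since (B) preserves $u+v$ and (C) preserves $u-v$, the complete list of terms is as follows.

| $\pi$ | vacancies | move | labels moved | $m$ | contribution |
|---|---|---|---|---|---|
| $21$ | $N+1,\ N-1$ | C | $N+2,\ N$ | $p$ | $2\chi[1]$ |
| $211$ | $N+1,\ N-2$ | B | $N+2,\ N-3$ | $2$ | $\chi[1^4]$ |
| $22$ | $N,\ N-1$ | B | $N+1,\ N-2$ | $1$ | $\chi[211]$ |
| | | B | $N+2,\ N-3$ | $1$ | $-\chi[1^4]$ |
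| | | C | $N+2,\ N+1$ | $1$ | $-\chi[\varnothing]$ |
| | | C | $N+2,\ N+1$ | $p$ | $2\chi[\varnothing]$ |
| $31$ | $N+2,\ N+1,\ N-1$ | A | $N+3$ | $1$ | $\chi[\varnothing]$ |
| | | B | $N+3,\ N$ | $1$ | $\chi[22]$ |
| | | B | $N+3,\ N-2$ | $2$ | $\chi[211]$ |
| | | B | $N+3,\ N-3$ | $1,2$ | these two cancel |

It follows that:

- $\nabla[21]$ has only restricted composition factors;
- $\nabla[211]$ has exactly the factors $L[211]$ and $L[1^4]$;
- $\nabla[22]$ has exactly the factors $L[22]$, $L[211]$ and $L(\lambda)$;
- $\nabla[31]$ contains $L[22]$ once and $L(\lambda)$ at most twice, and its other factors are among $L[31]$, $L[211]$, $L[1^4]$.

**Failure of (a).** Suppose (a) holds, and put $M=F_\lambda(\nabla[21]\otimes V)$. By Donkin's tensor product formula [J, II.E.9], $T_\lambda\otimes V^*$ is a direct sum of modules $T_\kappa\otimes T(\sigma)^{(1)}$. Each $F_\kappa\nabla[21]$ is a trivial module, because $\nabla[21]$ has only restricted factors. Hence $M$ is tilting. Moreover,
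$$[M:L(\gamma)]=[\nabla[21]\otimes V:L(\lambda+p\gamma)].$$

The module $\nabla[21]\otimes V$ is filtered by the $\nabla([21]\pm\varepsilon_i)$ with dominant highest weight. By linkage, such a factor contributes only if the coordinates of $[21]+\rho\pm\varepsilon_i$ all lie in the image of $z$.

The consecutive integers in that image are the pairs $z(u),z(u+1)$ with $u\equiv N\pmod2$. The labels of $21$ are $N+2,N,N-2,N-3,\dots,\frac12$. So only $\nabla[31]$, $\nabla[22]$ and $\nabla[211]$ can contribute.

Thus $M$ has two composition factors $L(\omega_2)$, at most three trivial factors, and no others. But a tilting module with this highest weight multiplicity contains $T(\omega_2)^{\oplus2}$, which has four trivial factors. This is a contradiction.

**Failure of (d).** Put $\mu=[211]$, so that $\mu-\lambda=(p,p-1,1,0,\dots,0)$. The $G_1$-head of $\Delta[22]$ is $L(\lambda)$-isotypic, and its only other $G_1$-composition factor is $L(\mu)$. By (2), $E(\lambda,\mu)\neq0$, and hence $E(\mu,\lambda)\ne0$.

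Apply Lemma 3 to a dominant weight $\gamma$ of $E(\mu,\lambda)$. Case (i) gives $H(\gamma)\le1$ and $\gamma\in\mathbb ZR$, so $\gamma=0$. Case (ii) is impossible, since $\lambda<\mu$. In case (iii), comparing coordinates modulo $p$ gives $\alpha=\alpha_2$ and $\gamma=\omega_2$.

If $\operatorname{Ext}^1_{G_1}(L(\mu),L(\lambda))^{(-1)}$ were tilting, it would therefore be a nonzero sum of copies of $k$ and $T(\omega_2)$, and would have nonzero invariants. Its invariants are $\operatorname{Ext}^1_G(L(\mu),L(\lambda))$. This space is zero, because $L(\lambda)$ is not a composition factor of $\nabla(\mu)$. ∎
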